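\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\C{\mathbb{C}}
\newcommand{\fe}{\mathrm{e}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
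\numberwithin{equation}{section}

\begin{document}

\title[A spectral splitting method for the cubic NLS]{A spectral splitting method for the cubic nonlinear Schr\"odinger equation without loss of derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the 1D periodic cubic nonlinear Schr\"odinger equation with $H^\gamma$ data, the convergence orders known for splitting methods and low-regularity integrators tend to zero with $\gamma$. We construct an explicit, mass-conserving one-step method whose order does not depend on the regularity. For any prescribed $\kappa>0$ and any $u_0\in L^2$, focusing or defocusing, it satisfies
$$
\max_n\|u(t_n)-u^n\|_{L^2}\le C\big(\tau^\kappa+\|\Pi_{>N}u_0\|_{L^2}\big),
$$
and one step takes $O(N\log^8(N/\tau))$ operations. The same estimate holds in $H^\gamma$ for $H^\gamma$ data, and there is no step size restriction. In particular, for $\gamma>0$ the solution is computed to accuracy $\varepsilon$ in $L^2$ with $O(\varepsilon^{-1/\gamma}\log^8(1/\varepsilon))$ operations, which is optimal up to the logarithm.

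The method splits the flow according to the spectral parameter of the Zakharov--Shabat operator. This splitting is exact. After the dispersive phase is reduced modulo $2\pi$, its parts are non-stiff differential equations in $L^2$.
\end{abstract}

\maketitle

\section{Introduction}

We consider the time integration of the cubic nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{model}
\left\{\begin{aligned}
&i\partial_tu+\partial_x^2u=\lambda|u|^2u&&\text{for }x\in\T=\R/2\pi\Z\text{ and }t\in(0,T],\\
&u(0)=u_0\in H^\gamma(\T),
\end{aligned}\right.
\end{equation}
with $\gamma\ge0$ and $\lambda=\pm1$. The opposite sign in front of $\partial_x^2$ is covered by complex conjugation. Bourgain \cite{Bo} proved that \eqref{model} is globally well-posed for these $\gamma$ and that the mass $\|u(t)\|_{L^2}^2$ is conserved. Below $L^2$ the problem is ill-posed \cite{GO}. We write $u(t)=S_tu_0$.

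The classical analysis of splitting methods uses two derivatives of the solution for each order of accuracy \cite{Lubich}. Low-regularity integrators, starting with Ostermann and Schratz \cite{OS}, reduce this loss. Wu and Yao \cite{WY} removed it at first order in $H^\gamma$ for $\gamma>\frac32$. For rough data, Ostermann, Rousset and Schratz \cite{ORS} analyzed a filtered Lie splitting. Wu \cite{Wu} obtained better rates with a mass-conserving splitting that propagates the high Fourier modes by $\fe^{i\tau\partial_x^2}$ and a phase proportional to the mass. Cao, Li, Wu and Yao \cite{CLWY} recently improved these rates for $\gamma\le1$. The following table lists these results and the best ones we know for smoother data. Here $a-$ stands for any number less than $a$.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
\toprule
Method&Data in $H^\gamma$&Order in $L^2$\\
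\midrule
Ostermann--Rousset--Schratz \cite{ORS}&$0<\gamma\le2$&$\gamma/2$\\
Wu \cite{Wu}&$0<\gamma<1$&$4\gamma/(4+\gamma)$\\
&$1\le\gamma\le2$&$\frac25(1+\gamma)-$\\
Cao--Li--Wu--Yao \cite{CLWY}&$0<\gamma\le1$&$\min\{\frac32\gamma,\frac12(1+\gamma)\}-$\\
Cao--Li--Lin \cite{CLL}&$\gamma=\frac23$ and $\gamma=\frac53$&$1-$ and $2$\\
Luo--Wang--Wang \cite{LWW}&$\gamma=2$&$3$\\
\bottomrule
\end{tabular}
\end{center}

All of these methods use a number of operations per step that is nearly linear in the number of Fourier modes. This requirement is what makes the problem difficult: Picard iteration of Duhamel's formula is very accurate for $L^2$ data, but no fast way to evaluate its oscillatory integrals is available. We show that a nearly linear cost per step is compatible with every order of convergence, for all data in $L^2$.

\subsection{Main result}
The scheme of \cite{Wu} exploits the fact that low and high Fourier modes evolve almost independently. They become exactly independent if frequency is measured by the spectral parameter $z$ of the Zakharov--Shabat operator.

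We cut a strip around the real $z$-axis into rectangles $\cC_j$, $j\in\Z$, of bounded size. Given a trigonometric polynomial $f$ and a step size $\tau$, we attach to each rectangle a Hamiltonian
$$
G_j(\bw)=\frac1{2\pi i}\oint_{\partial\cC_j}\phi_j(z)\big(\Delta(z;\bw)-\cos\pi z\big)\,dz.
$$
Here $\Delta$ is the Floquet discriminant of the potential $\bw$, and $\phi_j$ is an explicit weight that depends on $f$ and $\tau$. If $\Phi^J_s$ denotes the flow of $\sum_{j\in J}G_j$, then
\begin{equation}\label{intro-split}
S_\tau f=\Phi^J_1\,\Phi^{\Z\setminus J}_1f\qquad\text{for every }J\subset\Z.
\end{equation}
In the weights $\phi_j$ the dispersive phase is reduced modulo $2\pi$. As a result, the vector fields in \eqref{intro-split} are Lipschitz on bounded sets of $L^2$, with constants independent of the frequency. We take for $J$ the rectangles near the origin. Then the other factor moves $f$ by an exponentially small amount. We compute $\Phi^J_1f$ by Taylor's method, and we evaluate the vector field by a fast nonlinear Fourier transform. This defines an explicit map $\cS_\tau\approx S_\tau$ with an integer accuracy parameter $m$; the full definition is in Section \ref{sec:construction}.

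Let $\Pi_{\le N}$ be the projection onto the Fourier modes $|k|\le N$, and let $\Pi_{>N}=I-\Pi_{\le N}$. For positive integers $N,L,m$ put $\tau=T/L$, $t_n=n\tau$ and $K=mN$. The scheme is
\begin{equation}\label{scheme}
u^0=\Pi_{\le N}u_0,\qquad
u^{n+1}=\frac{\|u^n\|_{L^2}}{\|\Pi_{\le K}\cS_\tau u^n\|_{L^2}}\,\Pi_{\le K}\cS_\tau u^n,\qquad 0\le n<L,
\end{equation}
with $u^{n+1}=u^n$ if the denominator vanishes.

\begin{theorem}\label{thm:main}
Let $\lambda=\pm1$, $\gamma\ge0$ and $T,R>0$. There are constants $C,c>0$, depending only on $\gamma$, $T$ and $R$, such that the following holds whenever $\|u_0\|_{H^\gamma}\le R$, $N,L\ge1$ and $m\ge C\log(2NL)$.
\begin{itemize}
\item[(1)] The numerical solution \eqref{scheme} satisfies
\begin{equation}\label{main-error}
\max_{0\le n\le L}\|u(t_n)-u^n\|_{H^\gamma}\le C\big(\|\Pi_{>N}u_0\|_{H^\gamma}+\fe^{-cm}\big).
\end{equation}
\item[(2)] The mass is conserved: $\|u^n\|_{L^2}=\|u^0\|_{L^2}$ for all $n$.
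\item[(3)] Each step takes at most $CNm^8$ operations.
\end{itemize}
\end{theorem}

Given $\kappa>0$, take $m=\lceil C_\kappa\log(2NL)\rceil$ with $C_\kappa$ large. The case $\gamma=0$ of the theorem then gives
\begin{equation}\label{any-order}
\max_{0\le n\le L}\|u(t_n)-u^n\|_{L^2}\le C\big(\tau^\kappa+\|\Pi_{>N}u_0\|_{L^2}\big)
\end{equation}
at the cost $O(N\log^8(2NL))$ per step. The last term is due to the truncation of the data, and it is $O(N^{-\gamma})$ if $u_0\in H^\gamma$. Since $L=1$ is allowed, we also obtain the following.

\begin{corollary}\label{cor:work}
Let $\gamma,T,R>0$ and $0<\varepsilon<\frac12$. For $\|u_0\|_{H^\gamma}\le R$, the scheme computes $u(T)$ with $L^2$ error at most $\varepsilon$ in $O(\varepsilon^{-1/\gamma}\log^8(1/\varepsilon))$ operations. Conversely, every deterministic algorithm that reads at most $n$ Fourier coefficients of $u_0$ has error at least $R(1+n^2)^{-\gamma/2}$ for some such $u_0$.
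\end{corollary}

\begin{remark}
(1) Estimate \eqref{any-order} exceeds every order in the table, and it holds on the whole range $\gamma\ge0$ of well-posedness. By \eqref{main-error} there is no loss of derivatives in any higher Sobolev norm either. The theorem concerns a new scheme. It says nothing about the rates of the schemes in \cite{Wu} themselves.

(2) Consider the total work needed for the value at the final time. The fast algorithm in \cite{CLWY} needs about $\varepsilon^{-1/\gamma}$ operations for $\gamma\le\frac12$, which is already nearly optimal, and about $\varepsilon^{-3/(1+\gamma)}$ operations for $\frac12<\gamma\le1$. Corollary \ref{cor:work} gives the optimal exponent for every $\gamma>0$.

(3) Mass conservation is enforced by the scalar factor in \eqref{scheme}. The proof shows that this factor does not affect the accuracy.
\end{remark}

\subsection{Further discussions}
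Schemes that are exact in time were obtained from explicit formulas by Alama Bronsard, Chen and Dolbeault \cite{ACD} for the Benjamin--Ono, Calogero--Sutherland and Szeg\H{o} equations; see \cite{AL} for $L^2$ data. Those schemes do not cover \eqref{model}.

Our construction combines several known ideas. The Lax pair is due to Zakharov and Shabat \cite{ZS}, and the calculus of the monodromy matrix can be found in \cite{FT}. Behind the reduction modulo $2\pi$ is the fact that action variables generate periodic flows; see \cite{MV,GK} for the defocusing equation. We do not use action-angle variables. Instead we prove \eqref{intro-split}, for both signs of $\lambda$, by a factorization argument of the type in \cite{RS}. Killip and Vi\c{s}an \cite{KV} used commuting flows with Lipschitz vector fields to approximate an integrable equation. Fast evaluation of the monodromy matrix by divide and conquer is due to Wahls and Poor \cite{WP}. We need exponential accuracy, so we organize it as a butterfly algorithm \cite{CDY}. The stability proof is a Strichartz perturbation argument for a continuous-time extension of the numerical solution, as in \cite{Wu,CLWY}.

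The method depends on complete integrability, so it does not extend to other powers or to higher dimensions. Operations are counted in exact arithmetic. The constants in our proof grow rapidly with $R$ and $T$, and we have not optimized the exponent $8$. We report no numerical experiments and make no claim about performance at moderate accuracy.

\subsection{Organization}
Section \ref{sec:tools} contains the notation and the estimates for the monodromy matrix. The map $\cS_\tau$ is constructed in Section \ref{sec:construction}, and \eqref{intro-split} is proved in Section \ref{sec:split}. Section \ref{sec:errors} bounds the error and the cost of one step. Section \ref{sec:proof} proves stability and completes the proofs of the main results.

\section{Notation and technical tools}\label{sec:tools}

\subsection{Notation}
We write $f=\sum_k\hat f_k\fe^{ikx}$ and $\langle k\rangle=(1+k^2)^{1/2}$, and we set
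$$
\|f\|^2=\|f\|_{L^2}^2=\sum_k|\hat f_k|^2,\qquad \|f\|_{H^\gamma}^2=\sum_k\langle k\rangle^{2\gamma}|\hat f_k|^2.
$$
The space of trigonometric polynomials of degree at most $N$ is $\cP_N$. For matrices, $|\cdot|$ is the operator norm. Unless stated otherwise, $C$ and $c$ denote positive constants that depend only on $T$, $R$ and an integer $B$, which is fixed in terms of $R$ in Lemma \ref{lem:cells}. They may change from line to line. An \emph{operation} is an arithmetic operation, a comparison, an integer part, or the evaluation of an elementary function.

A \emph{potential} is a pair $\bw=(q,r)$ in $\cH=L^2(\T)\times L^2(\T)$, with norm $\|\bw\|=\max\{\|q\|,\|r\|\}$. To $f\in L^2(\T)$ corresponds the potential $\bff=(f,\frac\lambda2\bar f)$, and $\|\bff\|=\|f\|$. Potentials of this form are called \emph{real}.

\subsection{Well-posedness and Strichartz estimates}
We use the following results of Bourgain \cite{Bo}; see also \cite[Lemma 2.3]{Wu} for the form of (2).

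\begin{lemma}\label{lem:bourgain}
\begin{itemize}
\item[(1)] Smooth data give smooth solutions of \eqref{model}. If $\gamma\ge0$ and $\|f\|_{H^\gamma},\|g\|_{H^\gamma}\le R$, then
$$
\|S_tf\|_{L^4([0,T]\times\T)}\le C,\qquad \sup_{0\le t\le T}\|S_tf-S_tg\|_{H^\gamma}\le C_\gamma\|f-g\|_{H^\gamma}.
$$
\item[(2)] If $i\partial_te+\partial_x^2e=F$ on $I=[a,b]\subset[0,T]$, then
$$
\|e\|_{L^\infty_tL^2_x(I)}+\|e\|_{L^4_{tx}(I)}\le C\big(\|e(a)\|+\|F\|_{L^{4/3}_{tx}(I)}\big).
$$
\end{itemize}
\end{lemma}

\subsection{The monodromy matrix}
For $\bw\in\cH$ and $z\in\C$ let
$$
U=\frac{iz}2\sigma+Q,\qquad\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad Q=\begin{pmatrix}0&q\\r&0\end{pmatrix}.
$$
The transfer matrix $\Psi(y,x;z)$ solves $\partial_y\Psi=U(y)\Psi$ with $\Psi(x,x;z)=I$. By Gronwall's inequality,
\begin{equation}\label{Psi-bound}
|\Psi(y,x;z)|\le\exp\Big(\tfrac12|\im z|(y-x)+\int_x^y|Q|\Big),\qquad y\ge x.
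\end{equation}
The monodromy matrix, the discriminant and the traceless part are
$$
\M(x,z;\bw)=\Psi(x+2\pi,x;z),\qquad\Delta(z;\bw)=\tfrac12\tr\M,\qquad\M^\circ=\M-\Delta I.
$$
They are entire in $(z,\bw)$. We have $\det\M=1$ and $\partial_x\M=[U,\M]$, so $\Delta$ does not depend on $x$. Variation of constants gives
\begin{equation}\label{dDelta}
d\Delta=\frac12\int_0^{2\pi}\tr(\M\,dU)\,dx.
\end{equation}
The discriminant is invariant under translations of $\bw$ and under $(q,r)\mapsto(\fe^{i\theta}q,\fe^{-i\theta}r)$. If $\bw$ is real, the constant matrix $\big(\begin{smallmatrix}0&1\\\lambda/2&0\end{smallmatrix}\big)$ conjugates $\overline{U(\bar z)}$ to $U(z)$. Hence $\overline{\Delta(\bar z)}=\Delta(z)$ in this case.

For a periodic matrix function $V\in H^1(\T)$, differentiation of $\Psi(x+2\pi,y)V(y)\Psi(y,x)$ in $y$ shows that
\begin{equation}\label{commutator}
[V(x),\M(x)]=\int_x^{x+2\pi}\Psi(x+2\pi,y)\big(\partial_yV-[U,V]\big)\Psi(y,x)\,dy.
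\end{equation}
Therefore, if $\bw$ depends on a parameter $s$, then
\begin{equation}\label{zero-curv}
\partial_sQ=\partial_xV-[U,V]\quad\Longrightarrow\quad\partial_s\M=[V,\M].
\end{equation}

\begin{lemma}\label{lem:mono}
Let $Z(x,z)=\M(x,z;\bw)-\fe^{i\pi z\sigma}$ and $\eta_\bw(z)=\sum_k(|\hat q_k|+|\hat r_{-k}|)/|z-k|$. The following estimates hold with constants that depend only on an upper bound for $\|\bw\|$, and in {\rm(2)} also on $B$.
\begin{itemize}
\item[(1)] $|Z(x,z)|\le C\fe^{\pi|\im z|}\eta_\bw(z)$ for $z\notin\Z$.
\item[(2)] $\sum_{k\in\Z}|Z(x,k+\zeta)|^2\le C$ for $|\im\zeta|\le B$.
\item[(3)] $\sum_{k\in\Z}|\Delta(k;\bw)-(-1)^k|\le C$.
\end{itemize}
\end{lemma}

\begin{proof}
By translation we may take $x=0$. Let $\Psi_0(y)=\fe^{izy\sigma/2}$. Then
$$
\Psi(y,0)-\Psi_0(y)=Y(y)+\int_0^y\Psi_0(y-\xi)Q(\xi)\big(\Psi(\xi,0)-\Psi_0(\xi)\big)\,d\xi,
$$
where $Y$ is the off-diagonal matrix with entries
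$$
Y_{12}=\fe^{izy/2}\int_0^y\fe^{-iz\xi}q(\xi)\,d\xi,\qquad Y_{21}=\fe^{-izy/2}\int_0^y\fe^{iz\xi}r(\xi)\,d\xi.
$$
Put $h(y,z)=\fe^{-|\im z|y/2}|Y(y)|$. The Gronwall and Cauchy--Schwarz inequalities give
$$
\fe^{-\pi|\im z|}|Z(0,z)|\le h(2\pi,z)+C\|h(\cdot,z)\|_{L^2(0,2\pi)}.
$$
Integrating the Fourier series of $q$ and $r$ term by term, we get $h\le2\eta_\bw(z)$. This proves (1). Bessel's inequality gives $\sum_kh(y,k+\zeta)^2\le C$ for each $y\in[0,2\pi]$. This proves (2).

For (3), write $\M(0,k)=(-1)^k(I+A_k)$, so that $|A_k|=|Z(0,k)|$. Since $\det\M=1$, we have $\tr A_k=-\det A_k$. Hence $|\Delta(k)-(-1)^k|\le\frac12|A_k|^2$, and (3) follows from (2).
\end{proof}

\section{Construction of the numerical method}\label{sec:construction}

In Sections \ref{sec:construction}--\ref{sec:errors} we fix an integer $K\ge1$, a step size $0\le\tau\le T$, and $f\in\cP_K$ with $\|f\|\le R$. We put $\mu=\|f\|^2$. The constants are independent of $K$, $\tau$ and $f$, except where we say otherwise.

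\subsection{The split Hamiltonians}

\noindent\textbf{Step 1: Choosing the cells.}
Let $B$ be a positive integer. For $j\in\Z$ let $a_j$ minimize $\eta_\bff$ among the $B$ points of $\Z+\frac12$ in $(2jB,2jB+B)$. Then $B\le a_{j+1}-a_j\le3B$. Define the cells
$$
\cC_j=\{z:\ a_j\le\re z\le a_{j+1},\ |\im z|\le B\},
$$
with positively oriented boundaries $\Gamma_j$. Define also the open sets
$$
\Omega=\{|\im z|>B-\tfrac14\}\cup\bigcup_j\{|\re z-a_j|<\tfrac14\},\qquad\Omega_j=\{\dist(z,\Gamma_j)<\tfrac14\}\subset\Omega.
$$
Since $|\sin\pi z|^2=\sin^2(\pi\re z)+\sinh^2(\pi\im z)$, on $\Omega$ we have
\begin{equation}\label{sin-bound}
\dist(z,\Z)\ge\tfrac14,\qquad|\sin\pi z|\ge\tfrac13\fe^{\pi|\im z|},\qquad|\cot\pi z|\le2.
\end{equation}
Set
$$
\chi(z;\bw)=\frac{\Delta(z;\bw)-\cos\pi z}{\sin\pi z}.
$$

\begin{lemma}\label{lem:cells}
One can choose $B$, depending only on $R$, so that $|\chi(z;\epsilon\bff)|\le\frac18$ for all $z\in\Omega$ and all complex $\epsilon$ with $|\epsilon|\le3$.
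\end{lemma}

\begin{proof}
Here the constants depend only on $R$. The sequence $|k+\frac12|^{-1}$ is in $\ell^{4/3}$, so Young's inequality gives $\|\eta_\bff\|_{\ell^4(\Z+1/2)}\le C$. Hence $\eta_\bff(a_j)\le CB^{-1/4}$. If $|\re z-a_j|<\frac14$, then $\eta_\bff(z)\le2\eta_\bff(a_j)$. If $|\im z|>B-\frac14$, then $\eta_\bff(z)\le CB^{-1/2}$ by Cauchy--Schwarz. By Lemma \ref{lem:mono}(1) and \eqref{sin-bound}, $|\chi(z;\epsilon\bff)|\le CB^{-1/4}$ on $\Omega$.
\end{proof}

We fix such a $B$ from now on.

\medskip\noindent\textbf{Step 2: The quasi-momentum.}
For $z\in\Omega$ and $|\chi|\le\frac16$ define, with principal branches,
\begin{equation}\label{def-p}
\varrho=(1-2\chi\cot\pi z-\chi^2)^{1/2},\qquad p=z-\frac2\pi\arctan\frac{\chi}{1+\varrho}.
\end{equation}
Then $|\varrho|\ge\frac12$ and $|p-z|+|\varrho-1|\le C|\chi|$. Moreover,
$$
\cos\pi p=\cos\pi z+\chi\sin\pi z,\qquad\sin\pi p=\varrho\sin\pi z.
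$$
The first identity holds because $\vartheta=\tan\frac\pi2(p-z)=-\chi/(1+\varrho)$ solves $(\chi+2\cot\pi z)\vartheta^2+2\vartheta+\chi=0$. The second follows from the first up to a sign, and continuity from $\chi=0$ fixes the sign.

Taking $\chi=\chi(z;\bw)$ defines $p(z;\bw)$, with $\cos\pi p=\Delta$. Put $\Sigma=\M^\circ/(i\sin\pi p)$. From $\det\M=1$ and \eqref{dDelta} we get
\begin{equation}\label{Sigma}
\Sigma^2=I,\qquad\M=\fe^{i\pi p\Sigma},\qquad\partial_x\Sigma=[U,\Sigma],\qquad dp=\frac1{2\pi i}\int_0^{2\pi}\tr(\Sigma\,dU)\,dx.
\end{equation}
When no potential is indicated, $p$ means $p(z;\bff)$.

\medskip\noindent\textbf{Step 3: Reducing the phase.}
For $t\in\R$ let $\red(t)\in[-\pi,\pi)$ be congruent to $t$ modulo $2\pi$. With $k_j=a_j+\frac12\in\Z$, define the real polynomial
$$
g_j(y)=\tau(y-k_j)^2+\red(2\tau k_j)\,(y-k_j)+\red\big(\tau(k_j^2+2\lambda\mu)\big).
$$
It is bounded, uniformly in $j$, on any fixed neighborhood of $\cC_j$. There are integers $n_j,n_j'$ such that
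\begin{equation}\label{mod}
\tau(y^2+2\lambda\mu)-g_j(y)=2\pi(n_jy+n_j').
\end{equation}
Thus at the integers $g_j$ agrees, modulo $2\pi$, with the dispersive phase corrected by the mass. The weights are
\begin{equation}\label{def-phi}
\phi_j(z)=\frac{g_j(p(z;\bff))}{\sin\pi p(z;\bff)},\qquad z\in\Omega_j.
\end{equation}
They are holomorphic, and by Step 2
\begin{equation}\label{phi-bound}
|\phi_j|\le C,\qquad\Big|\phi_j(z)-\frac{g_j(z)}{\sin\pi z}\Big|\le C|\Delta(z;\bff)-\cos\pi z|\quad\text{on }\Omega_j.
\end{equation}
The weights are now frozen, and we define for all $\bw\in\cH$
$$
G_j(\bw)=\frac1{2\pi i}\oint_{\Gamma_j}\phi_j(z)\big(\Delta(z;\bw)-\cos\pi z\big)\,dz.
$$
If $dG=\int_0^{2\pi}(G_q\,dq+G_r\,dr)\,dx$, the \emph{Hamiltonian vector field} of $G$ is $(-iG_r,iG_q)$. By \eqref{dDelta}, that of $G_j$ is
\begin{equation}\label{def-X}
X_j(\bw)(x)=\frac1{4\pi}\oint_{\Gamma_j}\phi_j(z)\big(-\M_{12}(x,z;\bw),\ \M_{21}(x,z;\bw)\big)\,dz.
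\end{equation}
For $J\subset\Z$ let $G_J=\sum_{j\in J}G_j$, let $X_J$ be its Hamiltonian vector field, and let $\Phi^J_s$ be the flow of $X_J$. Lemma \ref{lem:uniform} shows that these are well defined.

\subsection{Approximation}
Let $m\ge2B$. Let $H=2^{d+1}B$, where $d\ge0$ is the least integer for which $H\ge mK$. Then $H<2mK$. The set of \emph{low cells} is
$$
J_0=\big\{j:\ \cC_j\subset\{|\re z|\le H\}\big\}.
$$

\noindent\textbf{Step 4: Evaluating the discriminant.}
Let $\bw\in\cP_H\times\cP_H$. For $0\le l\le d$ put $\rho_l=2^{l+1}B$. A \emph{pair of level $l$} consists of one of the $2^l$ dyadic intervals $I=[x_I,x_I+2\pi2^{-l}]\subset[0,2\pi]$ and a center $\zeta\in\rho_l(\Z+\frac12)$ with $|\zeta|<H$. Each level has $H/B$ pairs. To each pair we attach a matrix polynomial $\Psi_{I,\zeta}$ of degree at most $m$ in $z-\zeta$, which approximates $\Psi_I(z)=\Psi(x_I+|I|,x_I;z)$.
\begin{itemize}
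\item At level $d$, take the Taylor polynomial of degree $m$ of $y\mapsto\Psi(x_I+y,x_I;z)$ at $y=0$ and evaluate it at $y=|I|$. The result has degree at most $m$ in $z$.
\item At level $l<d$, let $I'$ and $I''$ be the left and right halves of $I$. Let $\zeta'$ be the center of level $l+1$ with $|\zeta-\zeta'|=\rho_l/2$. Expand $\Psi_{I'',\zeta'}\Psi_{I',\zeta'}$ in powers of $z-\zeta$ and discard the powers above $m$.
\end{itemize}
For $|\re z|\le H$ and $|\im z|\le B$ set $\widetilde\Delta(z;\bw)=\frac12\tr\Psi_{[0,2\pi],\zeta}(z)$, where $\zeta$ is a center of level $0$ nearest to $z$.

\medskip\noindent\textbf{Step 5: Integrating the low flow.}
For $j\in J_0$ divide $\Gamma_j$ into segments of length $\frac1{16}$. On each segment use the interpolatory quadrature rule at $m$ Chebyshev points (Fej\'er's rule). This rule has explicit positive weights and is exact for degree less than $m$. Write $\sum_\nu\omega_{j\nu}h(z_{j\nu})$ for the resulting approximation of $\frac1{2\pi i}\oint_{\Gamma_j}h\,dz$. Let $\widetilde\phi_j$ be given by \eqref{def-p} and \eqref{def-phi} with $\widetilde\Delta(z;\bff)$ in place of $\Delta(z;\bff)$. Define
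$$
\widetilde G(\bw)=\sum_{j\in J_0}\sum_\nu\omega_{j\nu}\,\widetilde\phi_j(z_{j\nu})\,\widetilde\Delta(z_{j\nu};\bw),\qquad\bw\in\cP_H\times\cP_H.
$$
This is a polynomial in the Fourier coefficients of $\bw$. Its Hamiltonian vector field $\widetilde X$ on $\cP_H\times\cP_H$ has the Fourier coefficients
$$
-\frac i{2\pi}\frac{\partial\widetilde G}{\partial\hat r_{-k}},\qquad\frac i{2\pi}\frac{\partial\widetilde G}{\partial\hat q_{-k}},\qquad|k|\le H.
$$
Starting from $\bff$, take $m$ steps of size $1/m$ with Taylor's method of degree $m$ for $\partial_s\bw=\widetilde X(\bw)$. We define $\cS_\tau f$ to be the first component of the result.

\section{The exact splitting}\label{sec:split}

The aim of this section is the following identity.

\begin{proposition}\label{prop:split}
For every $J\subset\Z$, the potential $\Phi^J_1\Phi^{\Z\setminus J}_1\bff$ is the real potential corresponding to $S_\tau f$.
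\end{proposition}

\subsection{Uniform bounds for the split flows}

\begin{lemma}\label{lem:uniform}
The vector field $X_J$ is entire on $\cH$, equals the weakly convergent sum $\sum_{j\in J}X_j$, and commutes with translations. On the ball $\|\bw\|\le R'$ it is bounded and Lipschitz, with constants depending only on $R'$, $R$ and $T$. Its flow is global on real potentials, keeps them real and preserves their norm.
\end{lemma}

\begin{proof}
Let $D(z;\bw)=\Delta(z;\bw)-\cos\pi z$. By \eqref{phi-bound} and the residue theorem,
$$
|G_j(\bw)|\le C\sum_{k\in\cC_j\cap\Z}|D(k;\bw)|+C\int_{\Gamma_j}|D(z;\bff)|\,|D(z;\bw)|\,|dz|.
$$
Integrate Lemma \ref{lem:mono}(2) over $\zeta\in[0,1]\pm iB$ and over $\zeta\in\frac12+i[-B,B]$. This gives $\sum_j\int_{\Gamma_j}|D|^2|dz|\le C$, both for $\bff$ and for $\bw$. Together with Lemma \ref{lem:mono}(3) and Cauchy--Schwarz, it follows that
$$
\sum_j|G_j(\bw)|\le C(R',R,T)\qquad\text{for }\|\bw\|\le R'+1.
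$$
By Vitali's theorem on complex lines, $G_J$ is entire and its directional derivatives may be computed term by term. Cauchy's estimates bound its first two derivatives on the ball of radius $R'$. This proves the bounds for $X_J$. Since $G_J$ is translation invariant, $X_J$ commutes with translations.

The contour $\Gamma_j$ is symmetric under conjugation, and $\overline{\phi_j(\bar z)}=\phi_j(z)$. Hence $G=G_J$ is real-valued on real potentials. At such a potential this forces $G_q=\frac\lambda2\overline{G_r}$, which says that $X_J$ is again a real potential. So the flow keeps potentials real. Invariance under $(q,r)\mapsto(\fe^{i\theta}q,\fe^{-i\theta}r)$ gives
$$
\partial_s\int qr\,dx=i\int(qG_q-rG_r)\,dx=0.
$$
Thus the norm of a real potential is conserved, and the flow is global.
\end{proof}

\begin{lemma}\label{lem:analytic}
Let $J\subset\Z$, $s_1,s_2\in[0,1]$ and $(q,r)=\Phi^J_{s_2}\Phi^{\Z\setminus J}_{s_1}\bff$. Then
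$$
\sum_k\fe^{2c|k|/K}\big(|\hat q_k|^2+|\hat r_k|^2\big)\le C.
$$
\end{lemma}

\begin{proof}
Let $\Phi=\Phi^J_{s_2}\Phi^{\Z\setminus J}_{s_1}$. By Lemma \ref{lem:uniform} and Gronwall's inequality, $\Phi$ is defined and holomorphic within a fixed distance $c_0$ of the real potentials of norm at most $R$. There it is bounded by $R+1$.

For complex $\xi$ with $|\im\xi|\le c/K$, the trigonometric polynomial $\bff(\cdot+\xi)$ is within $(\fe^c-1)R$ of the real potential $\bff(\cdot+\re\xi)$. So for small $c$ the map $\xi\mapsto\Phi(\bff(\cdot+\xi))$ is holomorphic and bounded on this strip. For real $\xi$ its Fourier coefficients are $(\hat q_k,\hat r_k)\fe^{ik\xi}$. By the identity theorem the same is true on the strip. Now take $\xi=\pm ic/K$.
\end{proof}

\subsection{The Lax pair at large spectral parameter}
In the rest of this section the constants may depend on $f$ and $K$, since we are proving an identity. Consider any family of potentials that is bounded in $H^2\times H^2$. Splitting the sum at $|k|=|z|/2$ shows that $\eta_\bw(z)\le C/|z|$ on $\Omega$. By Lemma \ref{lem:mono}(1), uniformly over the family,
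\begin{equation}\label{M-asym}
\M(x,z;\bw)=\fe^{i\pi z\sigma}+O\big(\fe^{\pi|\im z|}/|z|\big),\qquad z\in\Omega.
\end{equation}

Let $\bu(t)=(q,r)$ be the real potential corresponding to the smooth solution $S_tf$, and put
$$
P=\begin{pmatrix}z^2+2qr&-2izq-2q_x\\-2izr+2r_x&-z^2-2qr\end{pmatrix}.
$$
A direct computation and \eqref{model} give
\begin{equation}\label{lax}
\partial_xP-[U,P]=\begin{pmatrix}0&-2q_{xx}+4q^2r\\2r_{xx}-4qr^2&0\end{pmatrix}=2i\,\partial_tQ.
\end{equation}
So \eqref{zero-curv} applies with $V=-\frac i2P$. In particular $\Delta(z;\bu(t))$ does not depend on $t$, and neither does $p$. Let $\Sigma(t)$ be the matrix $\Sigma$ of $\bu(t)$, and let
$$
\Lambda(z)=p(z)^2+2\lambda\mu.
$$

\begin{lemma}\label{lem:asym}
We have $\Lambda\Sigma(t)-P=O(1/|z|)$ for $z\in\Omega$, uniformly in $x$ and $t\in[0,\tau]$.
\end{lemma}

\begin{proof}
It suffices to consider large $z$. By \eqref{M-asym} and Step 2, $p=z+O(1/z)$ and $\Sigma=\sigma+O(1/z)$. Let $\widetilde P=P+\frac2z\sigma\partial_tQ$. By \eqref{lax}, $\partial_x\widetilde P-[U,\widetilde P]=O(1/z)$. Then \eqref{commutator} and \eqref{Psi-bound} give $[\widetilde P,\M]=O(\fe^{\pi|\im z|}/|z|)$. Dividing by $\sin\pi p$, we get $[\widetilde P,\Sigma]=O(1/z)$.

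The matrices $\widetilde P$ and $\Sigma$ are traceless, so $\widetilde P\Sigma+\Sigma\widetilde P=2\alpha I$ for a scalar $\alpha$. Hence
$$
\widetilde P=\alpha\Sigma+\tfrac12[\widetilde P,\Sigma]\Sigma=\alpha\Sigma+O(1/z).
$$
The $(1,1)$ entry shows that $\alpha=z^2+O(z)$. The formula for $P$ shows that $\frac12\tr\widetilde P^2=z^4+O(z)$, and therefore $\alpha^2=z^4+O(z)$. Thus $\alpha=z^2+O(1/z)$, and
\begin{equation}\label{z2Sigma}
z^2\Sigma=P+O(1/z).
\end{equation}
By \eqref{Sigma} and \eqref{z2Sigma},
$$
\partial_zp=\frac1{2\pi}\int_0^{2\pi}\Sigma_{11}\,dx=1+\frac{\lambda\mu}{z^2}+O(z^{-3}).
$$
Integrate along the vertical ray from $z$ that leads away from the real axis. This ray lies in $\Omega$, and $p-z\to0$ on it. We obtain $p=z-\lambda\mu/z+O(z^{-2})$, so $\Lambda=z^2+O(1/z)$. The lemma now follows from \eqref{z2Sigma}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:split}}
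Let $\bw(s)$, $0\le s\le2$, start at $\bff$ and follow $X_{\Z\setminus J}$ on $[0,1]$ and $X_J$ on $[1,2]$. Then
$$
\partial_s\bw=\sum_j\theta_j(s)X_j(\bw),
$$
where $\theta_j$ is the indicator function of $[1,2]$ if $j\in J$, and of $[0,1)$ otherwise. By Lemma \ref{lem:analytic}, \eqref{M-asym} holds uniformly along $\bw(s)$. Write $\M^0$ and $\Sigma^0$ for the matrices $\M$ and $\Sigma$ of $\bff$.

\medskip\noindent\textbf{Step 1: A Lax pair for $\bw(s)$.}
On $\Omega_j$ let $F_j(s,x,z)=-\frac12\phi_j(z)\M^\circ(x,z;\bw(s))$. By \eqref{phi-bound} and \eqref{M-asym},
\begin{equation}\label{F-small}
F_j=-\tfrac i2g_j(z)\sigma+O(\langle j\rangle^{-1}).
\end{equation}
The Cauchy integral
$$
\frac1{2\pi i}\oint_{\Gamma_j}\frac{F_j(s,x,z)}{z-\zeta}\,dz
$$
defines a function $V_j^+(\zeta)$ inside $\Gamma_j$ and a function $V_j^-(\zeta)$ outside. By deforming the contour, both extend holomorphically to $\Omega_j$, and there $V_j^+-V_j^-=F_j$. In particular, $V_j^-$ is holomorphic on $\Omega$.

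The polynomial term in \eqref{F-small} does not contribute to $V_j^-$. Moving the contour inward by $\frac18$, we find
$$
|V_j^-(\zeta)|\le\frac C{\langle j\rangle(1+\dist(\zeta,\cC_j))}\qquad\text{for }\zeta\notin\operatorname{int}\cC_j.
$$
Hence $V=\sum_j\theta_jV_j^-$ converges locally uniformly on $\Omega$. It tends to $0$ as $\zeta\to\infty$ in $\Omega_*=\C\setminus\bigcup_j\operatorname{int}\cC_j$. Both statements are uniform in $s$ and $x$.

Since $\partial_xF_j=[U(z),F_j]$ and $U(z)-U(\zeta)=\frac i2(z-\zeta)\sigma$, we have
$$
\partial_xV_j^--[U(\zeta),V_j^-]=\frac i2\Big[\sigma,\frac1{2\pi i}\oint_{\Gamma_j}F_j\,dz\Big].
$$
By \eqref{def-X}, the right side is the off-diagonal matrix whose entries are the components of $X_j(\bw(s))$. Summing in the sense of distributions, we get $\partial_sQ=\partial_xV-[U,V]$. In particular $V\in H^1(\T)$, so \eqref{zero-curv} applies.

Fix $x$. For $\zeta\in\Omega$ let $E_1(s,\zeta)$ solve $\partial_sE_1=VE_1$ with $E_1(0)=I$. Then $E_1$ is holomorphic on $\Omega$, and
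\begin{equation}\label{E1}
\M(\bw(s))=E_1(s)\M^0E_1(s)^{-1},\qquad E_1(2,\zeta)\to I\quad\text{as }\zeta\to\infty\text{ in }\Omega_*.
\end{equation}

\noindent\textbf{Step 2: The corresponding matrix for NLS.}
Let $E(t,\zeta)$ solve $\partial_tE=-\frac i2PE$ with $E(0)=I$. It is entire in $\zeta$ and invertible, and $\M(\bu(t))=E\M^0E^{-1}$. For $\zeta\in\Omega$ put
$$
E_2(t)=E(t)\exp\big(\tfrac i2t\Lambda\Sigma^0\big).
$$
Since $E(t)\Sigma^0=\Sigma(t)E(t)$, we have $\partial_tE_2=\frac i2(\Lambda\Sigma(t)-P)E_2$. By Lemma \ref{lem:asym},
\begin{equation}\label{E2}
\M(\bu(\tau))=E_2(\tau)\M^0E_2(\tau)^{-1},\qquad E_2(\tau,\zeta)\to I\quad\text{as }\zeta\to\infty\text{ in }\Omega.
\end{equation}

\noindent\textbf{Step 3: The quotient is entire.}
The matrix $W=E_1(2)E_2(\tau)^{-1}$ is holomorphic on $\Omega$. Fix $j$, and for $\zeta\in\Omega_j$ let
$$
Y(s)=E_1(s)\exp\Big(-\frac i2g_j(p)\Sigma^0\int_0^s\theta_j\Big).
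$$
By \eqref{E1} and \eqref{def-phi}, $F_j=-\frac i2g_j(p)E_1\Sigma^0E_1^{-1}$. Therefore
$$
\partial_sY=(V+\theta_jF_j)Y=\Big(\theta_jV_j^++\sum_{l\ne j}\theta_lV_l^-\Big)Y,\qquad Y(0)=I.
$$
The coefficient is holomorphic on $\cC_j\cup\Omega_j$, so $Y(2)$ extends holomorphically to this set. By \eqref{mod} and \eqref{Sigma},
$$
W=Y(2)\exp\big(-i\pi(n_jp+n_j')\Sigma^0\big)E(\tau)^{-1}=(-1)^{n_j'}\,Y(2)\,(\M^0)^{-n_j}E(\tau)^{-1}\quad\text{on }\Omega_j.
$$
Each factor on the right is holomorphic on $\cC_j$. Thus $W$ extends to an entire function.

\medskip\noindent\textbf{Step 4: Conclusion.}
By \eqref{E1} and \eqref{E2}, $W\to I$ at infinity in $\Omega_*$. This set contains every $\Gamma_j$, so $W$ is bounded by the maximum principle. Liouville's theorem gives $W\equiv I$. Hence $\bw(2)$ and $\bu(\tau)$ have the same monodromy matrix $\M(x,\zeta)$ for all $x$ and all $\zeta\in\Omega$.

Let $Q_1$ and $Q_2$ be the matrices $Q$ of these two potentials. From $\partial_x\M=[U,\M]$ we get $[Q_1-Q_2,\M]=0$. The off-diagonal entries of this commutator are those of $Q_1-Q_2$ multiplied by $\pm(\M_{11}-\M_{22})$. By \eqref{M-asym}, this factor does not vanish for large $\zeta\in\Omega$. Hence $Q_1=Q_2$. \qed

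\section{Analysis of the local error}\label{sec:errors}

From here on the constants are again independent of $f$ and $K$. We prove the following.

\begin{proposition}\label{prop:local}
If $m\ge C\log(2K)$, then $\cS_\tau f$ is well defined,
$$
\|\cS_\tau f-S_\tau f\|\le\fe^{-cm},
$$
and $\cS_\tau f$ is computed in at most $CKm^7$ operations.
\end{proposition}

Since $H<2mK$, the assumption makes $(\log H)/m$ as small as we wish. Powers of $H$ can therefore be absorbed into $\fe^{-cm}$.

\subsection{Estimates on the high cells}

\begin{lemma}\label{lem:high}
With $d_j=\dist(0,\cC_j)$, we have $\|X_j(\bff)\|\le C\,3^{-d_j/K}$. Consequently,
$$
\|\Phi_1^{\Z\setminus J_0}\bff-\bff\|\le CK3^{-m}.
$$
\end{lemma}

\begin{proof}
Write $\bff=(q,r)$. For $|\epsilon|\le3$ let $p^\epsilon$ and $\Sigma^\epsilon$ be the quantities $p$ and $\Sigma$ of $\epsilon\bff$. They are defined by Lemma \ref{lem:cells}. The matrix
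$$
h(\epsilon,x)=\oint_{\Gamma_j}g_j(p^\epsilon)\Sigma^\epsilon(x,z)\,dz
$$
is holomorphic in $\epsilon$ and bounded by $C$. By \eqref{def-X}, $X_j(\bff)=\frac i{4\pi}(-h_{12},h_{21})$ at $\epsilon=1$.

We say that a function of $(x,z)$ has \emph{type $n$} if it is a trigonometric polynomial in $x$ of degree at most $nK$ whose coefficients are rational functions of $z$ with poles only in $[-nK,nK]$. Types add under multiplication, and they are preserved by $(\partial_x\pm iz)^{-1}$. By \eqref{Sigma},
\begin{gather*}
(\partial_x-iz)\Sigma^\epsilon_{12}=-2\epsilon q\Sigma^\epsilon_{11},\qquad(\partial_x+iz)\Sigma^\epsilon_{21}=2\epsilon r\Sigma^\epsilon_{11},\qquad(\Sigma^\epsilon_{11})^2+\Sigma^\epsilon_{12}\Sigma^\epsilon_{21}=1,\\
\partial_\epsilon p^\epsilon=\frac1{2\pi i}\int_0^{2\pi}(q\Sigma^\epsilon_{21}+r\Sigma^\epsilon_{12})\,dx.
\end{gather*}
At $\epsilon=0$ we have $\Sigma^\epsilon=\sigma$ and $p^\epsilon=z$. By induction, the coefficients of $\epsilon^n$ in $\Sigma^\epsilon$ and $p^\epsilon$ have type $n$. The same is then true for $g_j(p^\epsilon)\Sigma^\epsilon$.

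If $nK<d_j$, a function of type $n$ has no pole in $\cC_j$, and its integral over $\Gamma_j$ is zero. So $h$ vanishes at $\epsilon=0$ to order at least $d_j/K$. Schwarz's lemma gives $|h(1,x)|\le C3^{-d_j/K}$.

For $j\notin J_0$ we have $d_j\ge H-3B$. Summing a geometric series gives $\|X_{\Z\setminus J_0}(\bff)\|\le CK3^{-m}$. The last claim follows from Lemma \ref{lem:uniform} and Gronwall's inequality.
\end{proof}

\subsection{Estimates on the fast discriminant}

\begin{lemma}\label{lem:fast}
Let $m\ge C\log(2K)$. If $\bw\in\cP_H\times\cP_H$ and $\|\bw\|\le R+4$, then
$$
|\widetilde\Delta(z;\bw)-\Delta(z;\bw)|\le2^{-m}\qquad\text{for }|\re z|\le H,\ |\im z|\le B.
$$
The values of $\widetilde\Delta$ at $O(Hm)$ given points are computed from the Fourier coefficients of $\bw$ by a fixed sequence of $O(Hm^3)$ additions and multiplications.
\end{lemma}

\begin{proof}
For $Y=\sum_\nu Y_\nu(z-\zeta)^\nu$ put $|Y|_{\zeta,l}=\sum_\nu|Y_\nu|\rho_l^\nu$. This norm is submultiplicative and does not increase under truncation. If $|\zeta-\zeta'|=\rho_l/2$, then $|Y|_{\zeta,l}\le|Y|_{\zeta',l+1}$ by the binomial formula. Let $e_l$ be the maximum of $|\Psi_{I,\zeta}-\Psi_I|_{\zeta,l}$ over the pairs of level $l$.

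At every level $\rho_l|I|=4\pi B$. By \eqref{Psi-bound} there is a constant $A$ such that $|\Psi_I|\le A$ on $|z-\zeta|\le4\rho_l$. By Cauchy's estimates, $|\Psi_I|_{\zeta,l}\le\frac43A$, and the terms of degree above $m$ have norm at most $A4^{-m}$. Since $\Psi_I=\Psi_{I''}\Psi_{I'}$, it follows that
\begin{equation}\label{rec}
e_l\le(3A+e_{l+1})e_{l+1}+A4^{-m}.
\end{equation}

At level $d$ we have $\rho_d=H$ and $|I|=4\pi B/H$. For complex $y$ with $|y|\le4|I|$,
$$
|Q(x_I+y)|\le\fe^{4H|I|}\sqrt{2H+1}\,\|\bw\|\le CH.
$$
Hence $|\Psi(x_I+y,x_I;z)|\le C$ for such $y$ and $|z|\le5H$. Cauchy's estimates, first in $y$ and then in $z$, give $e_d\le C4^{-m}$.

As long as the errors are at most $1$, \eqref{rec} gives $e_l\le C(3A+2)^{d-l}4^{-m}\le H^C4^{-m}$. By the assumption on $m$ this is at most $2^{-m}$, so the bound propagates to $l=0$. Every $z$ in the statement is within $\rho_0=2B$ of a center of level $0$. This proves the error estimate.

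The Taylor coefficients $Q_0,\dots,Q_m$ of $Q$ at the $2^d$ points $x_I$ are obtained by $O(m)$ fast Fourier transforms, in $O(mH\log H)$ operations. The Taylor coefficients of $\Psi$ at $x_I$ are polynomials in $z$, determined by
$$
\Psi_0=I,\qquad(\nu+1)\Psi_{\nu+1}=\tfrac{iz}2\sigma\Psi_\nu+\sum_{\nu'\le\nu}Q_{\nu'}\Psi_{\nu-\nu'}.
$$
This takes $O(m^3)$ operations for each pair of level $d$. Each pair at the remaining $d=O(m)$ levels takes $O(m^2)$ operations, and each final evaluation takes $O(m)$. Every level has $H/B$ pairs, so the total is $O(Hm^3)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}
Let $\bw(s)=\Phi^{J_0}_s\bff$. By Proposition \ref{prop:split}, Lemma \ref{lem:high} and the Lipschitz continuity of $\Phi^{J_0}_1$,
\begin{equation}\label{low-only}
\|\bw(1)-\bu(\tau)\|\le C\fe^{-cm}.
\end{equation}
By Lemma \ref{lem:analytic} and $H\ge mK$, we also have $\|\Pi_{>H}\bw(s)\|\le C\fe^{-cm}$ for $0\le s\le1$.

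\emph{The vector field.} By Lemmas \ref{lem:cells} and \ref{lem:fast}, the computed values of $\chi$ at the nodes have modulus at most $\frac16$. So $\widetilde\phi_j$ is defined there, and $|\widetilde\phi_j-\phi_j|\le C2^{-m}$. Let $\by\in\cP_H\times\cP_H$ with $\|\by\|\le R+4$. The function $\phi_j\Delta(\cdot;\by)$ is holomorphic and bounded on the disc of radius $\frac14$ about the midpoint of each quadrature segment. The quadrature error on a segment is thus $O(8^{-m})$. There are $O(H)$ segments. Hence, up to an additive constant independent of $\by$, $\widetilde G(\by)$ differs from $G_{J_0}(\by)$ by at most $CH2^{-m}$. Cauchy's estimate gives
\begin{equation}\label{X-error}
\|\widetilde X(\by)-\Pi_{\le H}X_{J_0}(\by)\|\le C\fe^{-cm}\qquad\text{for }\|\by\|\le R+3.
\end{equation}
In particular $\widetilde X$ is bounded on this ball. By Cauchy's estimate again, it is Lipschitz on the ball of radius $R+2$. The constants do not depend on $H$ or $m$.

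\emph{Taylor's method.} Put $\by(s)=\Pi_{\le H}\bw(s)$. By \eqref{X-error} and Lemma \ref{lem:uniform},
$$
\|\partial_s\by-\widetilde X(\by)\|\le C\fe^{-cm}.
$$
A solution of $\partial_s\by=\widetilde X(\by)$ that starts in the ball of radius $R+1$ is holomorphic for complex $|s|\le c$ and stays in the ball of radius $R+2$. So one Taylor step differs from the flow of $\widetilde X$ by at most $C(cm)^{-m}$. Let $\varepsilon_l$ be the distance from the $l$th Taylor iterate to $\by(l/m)$. As long as $\varepsilon_l\le1$, Gronwall's inequality gives
$$
\varepsilon_{l+1}\le(1+C/m)\varepsilon_l+C\fe^{-cm},\qquad\varepsilon_0=0.
$$
By induction, $\varepsilon_l\le Cm\fe^{-cm}\le1$ for all $l\le m$. Together with \eqref{low-only}, this proves the error bound, after decreasing $c$.

\emph{The cost.} The values of $\eta_\bff$ needed in Step 1 form a discrete convolution of length $O(H)$, which takes $O(H\log H)$ operations. By Lemma \ref{lem:fast}, the weights $\widetilde\phi_j(z_{j\nu})$ take $O(Hm^3)$ operations, and $\widetilde G$ is evaluated by a fixed sequence of $O(Hm^3)$ additions and multiplications.

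We use the theorem of Baur and Strassen \cite{BS}, that is, differentiation in reverse mode. It turns such a sequence for a polynomial into a sequence, longer by at most a constant factor, for all of its first partial derivatives. So $\widetilde X$ takes $O(Hm^3)$ additions and multiplications.

For one Taylor step we run this sequence on power series in $s$, one coefficient at a time. The coefficient of $s^{l+1}$ in the solution is $1/(l+1)$ times that of $s^l$ in $\widetilde X$. Each addition or multiplication then costs $O(m^2)$ in total. The $m$ steps take $O(Hm^6)=O(Km^7)$ operations. \qed

\section{Stability and proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $u^0=\Pi_{\le N}u_0$, $K=mN$ and $v(t)=S_tu^0$. Apply Proposition \ref{prop:split} and Lemma \ref{lem:analytic} to $u^0$, with $N$ in place of $K$ and $t$ in place of $\tau$. This gives
\begin{equation}\label{v-analytic}
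\sum_k\fe^{2c|k|/N}|\hat v_k(t)|^2\le C,\qquad0\le t\le T.
\end{equation}
By Cauchy--Schwarz, $\sum_k\fe^{c|k|/(2N)}|\hat v_k|\le C\sqrt N$. This weighted sum is a submultiplicative norm. Therefore
\begin{equation}\label{Theta}
\Theta:=\sup_{0\le t\le T}\Big(\|\Pi_{>K}v\|_{L^\infty_x}+\|\Pi_{>K}(|v|^2v)\|_{L^\infty_x}\Big)\le CN^{3/2}\fe^{-cm}.
\end{equation}

\subsection{Stability}

\begin{lemma}\label{lem:stab}
Let $0\le n<L$, and let $u^1,\dots,u^n\in\cP_K$. Put
$$
\delta_l=u^{l+1}-\Pi_{\le K}S_\tau u^l,\qquad\Xi=\Theta+\sum_{l<n}\|\delta_l\|.
$$
If $\Xi\le c$, then $\|S_\tau u^n-v(t_{n+1})\|\le C\Xi$.
\end{lemma}

\begin{proof}
For $l\le n$ let $y(t)=S_{t-t_l}u^l$ on $I_l=[t_l,t_{l+1})$. Put $e=y-\Pi_{\le K}v$. On each $I_l$,
$$
i\partial_te+\partial_x^2e=F,\qquad F=\lambda\big(|y|^2y-\Pi_{\le K}(|v|^2v)\big).
$$
Moreover $e(0)=0$, and $e(t_{l+1})=\Pi_{\le K}e(t_{l+1}-)+\delta_l$ for $l<n$.

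Let $I=[a,b)\subset[0,t_{n+1})$. We claim that
\begin{equation}\label{e-lin}
\|e\|_{L^\infty_tL^2_x(I)}+\|e\|_{L^4_{tx}(I)}\le C\big(\|e(a)\|+\Xi+\|F\|_{L^{4/3}_{tx}(I)}\big).
\end{equation}
The projections are uniformly bounded on $L^{4/3}(\T)$ by M. Riesz's theorem. The part $\Pi_{\le K}e$ is given by Duhamel's formula on all of $I$, plus free solutions that start from the jumps $\delta_l$. So Lemma \ref{lem:bourgain}(2) gives \eqref{e-lin} for this part. The part $\Pi_{>K}e$ restarts from zero at each grid point. For it we apply Lemma \ref{lem:bourgain}(2) on each $I\cap I_l$ and use
$$
\sum_l\|F\|_{L^{4/3}_{tx}(I\cap I_l)}^4\le\|F\|^4_{L^{4/3}_{tx}(I)}.
$$
This proves \eqref{e-lin}.

Put $\xi(b)=\|e\|_{L^4_{tx}([a,b))}+\Xi$. Since $|y-v|\le|e|+\Theta$, H\"older's inequality gives
$$
\|F\|_{L^{4/3}_{tx}(I)}\le C\big(\|v\|^2_{L^4_{tx}(I)}+\xi^2\big)\xi+C\Xi.
$$
By Lemma \ref{lem:bourgain}(1), we can divide $[0,t_{n+1})$ into a bounded number of intervals on which $\|v\|_{L^4_{tx}}$ is less than any fixed small constant. On such an interval, with left endpoint $a$, we get
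$$
\xi(b)\le C(\|e(a)\|+\Xi)+C\xi(b)^3.
$$
The function $\xi$ is continuous and $\xi(a)=\Xi$. So $\xi\le C(\|e(a)\|+\Xi)$ on the whole interval, provided that $\|e(a)\|+\Xi$ is small. By \eqref{e-lin} the same bound holds for $\|e(t)\|$, including at the right endpoint, where a jump adds at most $\Xi$. Iterating over the intervals gives $\|e(t_{n+1}-)\|\le C\Xi$ if $\Xi$ is small enough. This proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Part (2) holds by the definition \eqref{scheme}. In particular $u^n\in\cP_K$ and $\|u^n\|\le R$. The assumption $m\ge C\log(2NL)$, with $C$ large, implies the assumption of Proposition \ref{prop:local} for $K=mN$. So that proposition applies at every step, and it gives part (3).

By Proposition \ref{prop:local} and \eqref{Theta}, there is $\delta=\fe^{-cm}$ such that
$$
\Theta\le\delta,\qquad\|\cS_\tau u^n-S_\tau u^n\|\le\delta\quad\text{for all }n<L.
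$$
By the assumption on $m$, we may take $L^2\delta^{1/2}$ as small as we wish. We claim that
\begin{equation}\label{claim}
\max_{0\le n\le L}\|u^n-v(t_n)\|\le2\delta^{1/2}.
\end{equation}
Both $u^n$ and $v(t_n)$ have norm $\nu=\|u^0\|$. So we may assume $\nu>\delta^{1/2}$.

We show by induction that $\|\delta_n\|\le3\delta$, in the notation of Lemma \ref{lem:stab}. Suppose this holds for all indices less than $n$. Then $\Xi\le3L\delta$, and Lemma \ref{lem:stab} gives
\begin{equation}\label{ind}
\|S_\tau u^n-v(t_{n+1})\|\le CL\delta,\qquad b:=\|\Pi_{>K}S_\tau u^n\|\le CL\delta.
\end{equation}
The exact flow conserves mass, so
$$
0\le\nu-\|\Pi_{\le K}S_\tau u^n\|=\nu-\sqrt{\nu^2-b^2}\le\frac{b^2}\nu\le CL^2\delta^{3/2}\le\delta.
$$
Hence the norm of $\Pi_{\le K}\cS_\tau u^n$ is within $2\delta$ of $\nu$, and in particular it is not zero. The scalar factor in \eqref{scheme} therefore moves this function by at most $2\delta$. Thus $\|\delta_n\|\le3\delta$, which closes the induction. Now \eqref{ind} gives $\|u^{n+1}-v(t_{n+1})\|\le CL\delta$, and \eqref{claim} follows.

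From here the constants may also depend on $\gamma$. Since $u^n\in\cP_K$, the bounds \eqref{claim} and \eqref{v-analytic} give
$$
\|u^n-v(t_n)\|_{H^\gamma}\le\langle K\rangle^\gamma\|u^n-v(t_n)\|+\|\Pi_{>K}v(t_n)\|_{H^\gamma}\le C(mN)^\gamma\fe^{-cm}.
$$
The factor $(mN)^\gamma$ is absorbed by decreasing $c$. Finally, Lemma \ref{lem:bourgain}(1) gives
$$
\|u(t_n)-v(t_n)\|_{H^\gamma}\le C\|\Pi_{>N}u_0\|_{H^\gamma}.
$$
The last two estimates prove \eqref{main-error}. \qed

\subsection{Proof of Corollary \ref{cor:work}}
Use Theorem \ref{thm:main} in $L^2$ with $L=1$, $N=\lceil C\varepsilon^{-1/\gamma}\rceil$ and $m=\lceil C'\log(1/\varepsilon)\rceil$, where $C$ and then $C'$ are chosen large. Since $\|\Pi_{>N}u_0\|\le RN^{-\gamma}$, this gives the upper bound.

For the lower bound, run the algorithm on $u_0=0$. There is an index $k$ with $|k|\le n$ whose coefficient it does not read. It therefore returns the same output for the two data $\pm R\langle k\rangle^{-\gamma}\fe^{ikx}$, which have $H^\gamma$ norm $R$. The corresponding solutions are negatives of each other and have $L^2$ norm $R\langle k\rangle^{-\gamma}$. So the error is at least $R\langle n\rangle^{-\gamma}$ for one of them. \qed

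\end{document}
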